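\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\rr}{\operatorname{rr}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sep}{^{\rm sep}}
\newcommand{\sh}{^{\rm sh}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}

\begin{document}
\title{Elimination of the Defect, Completion Defects and Local
Uniformization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
A valued function field which admits local uniformization is defectless
over some rational subfunction field. We prove a converse. Over an infinite
perfect field, and in every dimension, {\it embedded local uniformization}
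holds for all valuations if and only if every valued function field of
rank 1 is defectless over a single suitable transcendence basis. Moreover,
only the {\it completion defect} has to be eliminated, and only for function
fields with separable completion. The method also gives embedded local
uniformization, in all dimensions and characteristics, for separable
extensions of an Abhyankar function field which lie in its completed
algebraic closure.
\end{abstract}

\section{Introduction}
We write $vF$, $Fv$ and $\cO_v$ for the value group, the residue field and
the valuation ring of a valued field $(F,v)$. An extension of $v$ to the
algebraic closure $\tilde F$ is fixed. It determines the henselization
$F^h$ and the inertia field $F^i$. The completion is denoted by $F^c$.
Throughout, $k$ is an infinite perfect field with prime field $k_0$ and
characteristic exponent $p$. A \textbf{valued function field} is a finitely
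generated extension $F$ of $k$ with a valuation that is trivial on $k$. We
call it \textbf{real} if $vF$ is a nontrivial subgroup of $\R$. For a
subfield $K\supseteq k$, the \textbf{transcendence defect} is
\[
\delta(F|K)\>:=\>\trdeg F|K-\trdeg Fv|Kv-\rr vF/vK\>\geq\>0\>,
\]
where $\rr$ denotes the rational rank. We put $\delta(F):=\delta(F|k)$ and
call $(F,v)$ \textbf{Abhyankar} if $\delta(F)=0$.

For a finite extension $F|K$ of real valued fields, the \textbf{defect} and
the \textbf{completion defect} are
\[
d(F|K)\>=\>\frac{[F^h:K^h]}{(vF:vK)[Fv:Kv]}\>,\qquad
d_c(F|K)\>=\>\frac{[F^c:K^c]}{(vF:vK)[Fv:Kv]}\>.
\]
Both are powers of $p$, and $d_c$ divides $d$. Following Kuhlmann and Naseem
[KN], we call a valued field \textbf{q-defectless} if the \textbf{defect
quotient} $d/d_c$ is trivial for all of its finite extensions. The extension
$F|K$ is \textbf{tame} if $d(F|K)=1$, the index $(vF:vK)$ is prime to $p$,
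and $Fv|Kv$ is separable.

A \textbf{chart} of $(F,v)$ is a regular local ring $R$, essentially of
finite type over $k$, which has quotient field $F$ and is dominated by
$\cO_v$, together with a regular system of parameters $u_1,\ldots,u_m$. A
\textbf{monomial} in the chart is a unit of $R$ times a product of
nonnegative powers of the $u_j$. We say that $(F,v)$ is
\textbf{monomializable} if for every finite set
$Z\subset\cO_v\setminus\{0\}$ there is a chart in which all elements of $Z$
are monomials. This is the embedded form of local uniformization. Since $Z$
may contain generators of the local ring at the center of $v$ on any given
model, it implies the usual form.

Zariski [Z] proved local uniformization in characteristic 0. In positive
characteristic it is known up to dimension three (Cossart and Piltant [CP]),
for Abhyankar valuations (Knaf and Kuhlmann [KK1]), and after a finite
extension of $F$ which may be taken Galois [KK2] or purely inseparable
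(Temkin [T]). The general case is open.

Kuhlmann has stressed that local uniformization requires \emph{elimination of
ramification}: a chart yields a transcendence basis $T$ with
$F\subset k(T)^i$, so that $d(F|k(T))=1$ (see [K2], [K3]). His Generalized
Stability Theorem [K2] and Henselian Rationality Theorem [K4] produce such
bases in special cases, and [KN] studies how $d(F|k(T))$ depends on $T$ in
the Abhyankar case. We ask whether eliminating the defect is also
\emph{sufficient}. The difficulty is that $v$ may be as complicated on the
rational function field $k(T)$ as it is on $F$. One transcendence basis
gives no evident way to monomialize an arbitrary finite set.

To state the answer we need one more notion. A \textbf{valuation $p$-basis}
of $(F,v)$ is a set $S=\{s_1,\ldots,s_a,y_1,\ldots,y_b\}\subset\cO_v$ such
that
\[
\left.\begin{array}{l}
\mbox{the values $vs_i$ form a basis of $vF\otimes_\Z k_0$,}\\
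\mbox{the differentials of the residues $y_jv$ form a basis of
$\Omega_{Fv|k}$.}
\end{array}\right\}
\]
Valuation $p$-bases always exist and are algebraically independent over $k$.
We say that $(F,v)$ \textbf{admits elimination of the defect} if $F|k$ has a
transcendence basis $T$ which contains a valuation $p$-basis and satisfies
$d(F|k(T))=1$. If $(F,v)$ is Abhyankar, one can take $T=S$, by the
Generalized Stability Theorem. Finally, an element $z$ that is
transcendental over a subfield $E$ is called \textbf{valuation algebraic}
over $E$ if $\delta(E(z)|E)=1$. This means that $vE(z)/vE$ is a torsion
group and $E(z)v|Ev$ is algebraic.

\begin{theorem}[Equivalence Theorem]\label{main}
Fix $n\geq 1$, and consider only valued function fields $(F,v)$ with
$\trdeg F|k\leq n$. The following assertions are equivalent:
\begin{enumerate}
\item every $(F,v)$, of any rank, is monomializable;
\item every real $(F,v)$ has a chart in which the elements of some valuation
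$p$-basis are monomials;
\item every real $(F,v)$ admits elimination of the defect;
\item every real q-defectless $(F,v)$ has a transcendence basis $T$ which
contains a valuation $p$-basis and satisfies $d_c(F|k(T))=1$;
\item every real $(F,v)$ with $\delta(F)>0$ is a tame extension of a subfield
$E(z)$, where $k\subseteq E$ and $z$ is valuation algebraic over $E$.
\end{enumerate}
\end{theorem}

Assertions 3, 4 and 5 do not refer to models or singularities. Assertion 2
asks for just one chart, which need not dominate any given model. In
characteristic 0 there is no defect, so assertion 3 holds trivially and we
obtain a new proof of Zariski's theorem in its embedded form.

The closest earlier results are those of Cutkosky and Mourtada [CM] and of
San Saturnino [S]. In [CM], the multiplicity of a hypersurface singularity
is lowered along a valuation, provided that the singularity has a defectless
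finite linear projection. In [S], local uniformization is studied by means
of key polynomials, under hypotheses which exclude the defect. These are
sufficient conditions, imposed on the extensions that an algorithm
encounters. In Theorem~\ref{main} the transcendence basis can be chosen
freely, and the condition is necessary as well.

The equivalence already holds for a single valuation of minimal
transcendence defect:

\begin{theorem}\label{single}
Take a real valued function field $(F,v)$. Assume that every real valued
function field $F'$ with $\trdeg F'|k\leq\trdeg F|k$ and
$\delta(F')<\delta(F)$ is monomializable. Then $(F,v)$ is monomializable if
and only if it admits elimination of the defect. Both properties hold if
$(F,v)$ is not q-defectless.
\end{theorem}

So if embedded local uniformization fails, then it fails for a real
q-defectless function field which has nontrivial completion defect over
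every transcendence basis containing a valuation $p$-basis. In this sense
the defect quotient of [KN] is harmless.

Our method also yields new cases of local uniformization, with no restriction
on the characteristic, the dimension or the transcendence defect.

\begin{theorem}\label{uncond}
Take a real valued function field $(F,v)$ with an Abhyankar subfunction
field $K$ such that $F|K$ is separable and $F$ lies in the completion of
$\tilde K$. Then $(F,v)$ is monomializable.
\end{theorem}

Local uniformization was proved in [KK2] when $F$ lies in the completion of
$K$ itself. In that case $vF$ and $Fv|k$ are finitely generated. In
Theorem~\ref{uncond}, the field $F^h$ may contain any prescribed countably
generated separable-algebraic extension of $K$ (cf.\ the constructions in
[K1]). For instance, $vF$ may be $\Q$. The theorem applies to every
valuation obtained by substituting, for the variables of
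$k(t,x_2,\ldots,x_n)$, elements of the completed algebraic closure of
$k((t))$ that are algebraically independent over $k(t)$.

The proofs proceed by induction on the transcendence defect, removing one
valuation algebraic variable $z$ at a time. This scheme is also used in [T],
where the base field $E$ is enlarged at each step. The new step is
Proposition~\ref{dense}, which needs no field extension. We replace $v$ by
the Gauss valuation of a small disc around $z$, which has smaller
transcendence defect. We then move a chart of the Gauss valuation back to $v$
by a generic translation of $z$.

We do not prove local uniformization in positive characteristic: whether
assertion 3 of Theorem~\ref{main} holds for $p>1$ and $n\geq4$ remains open.
Finite ground fields are excluded because we need infinitely many
translations.

\section{Valuation theoretic preliminaries}
For general valuation theory we refer to [EP]. The transcendence defect is
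additive in towers. If $F|K$ is finitely generated and $\delta(F|K)=0$, then
$vF/vK$ and $Fv|Kv$ are finitely generated ([KN], Section 2.4).

\subsection{Results from the literature}

\begin{theorem}[{[KK1], Theorem 1.1}]\label{abh}
Every Abhyankar valued function field over $k$ is monomializable.
\end{theorem}

The hypothesis in [KK1] that $Fv|k$ be separable holds because $k$ is
perfect. The next result is the theorem of Novacoski and Spivakovsky on weak
embedded local uniformization. We apply it to the local domains essentially
of finite type over $k$ whose quotient fields have transcendence degree at
most $n$.

\begin{theorem}[{[NS], Theorem 1.2}]\label{rank}
If all real valued function fields of transcendence degree at most $n$ are
monomializable, then so are all valued function fields of transcendence
degree at most $n$.
\end{theorem}

\begin{lemma}[{[A], Lemma 12}]\label{quad}
Take a two-dimensional regular local ring $R_0$ and a valuation ring $\cO$ of
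its quotient field which dominates $R_0$. Assume that the residue field of
$\cO$ is algebraic over that of $R_0$. Then the successive quadratic
transforms $R_0\subset R_1\subset\ldots$ along $\cO$ are two-dimensional
regular local rings with union $\cO$.
\end{lemma}

\begin{lemma}[Perron's algorithm; see {[KK1]}, Section 4]\label{perron}
Given finitely many nonnegative elements of a finitely generated ordered
abelian group, there is a basis of positive elements in which all of them
have nonnegative coordinates.
\end{lemma}

\begin{lemma}[{[KN], Proposition 1.1 and Theorem 1.4}]\label{kn}
For a finite separable extension, the defect equals the completion defect. A
valued field $F$ is q-defectless if and only if $F^c|F$ is separable.
\end{lemma}

\subsection{Charts}
\begin{lemma}\label{spread}
Take a chart $R$ with parameters $u=(u_1,\ldots,u_m)$ and residue field
$\kappa$.

\noindent
a) \ Every finite subset of $R$ lies in a finitely generated subalgebra
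$B\subset R$ which is smooth over $k[u]$ and of which $R$ is a localization.
For every prime $\mathfrak q$ of $B$, the ring $B_{\mathfrak q}$ is regular,
and the $u_j$ lying in $\mathfrak q$ are part of a regular system of
parameters of $B_{\mathfrak q}$.

\noindent
b) \ If the residues of $y_1,\ldots,y_r\in R$ have differentials that form a
basis of $\Omega_{\kappa|k}$, then $R$ is a localization of an \'etale
$k[u,y]$-algebra.
\end{lemma}
\begin{proof}
As $k$ is perfect, $R$ is a localization of a smooth $k$-algebra, and the
sequence
\[
0\rightarrow\mathfrak m_R/\mathfrak m_R^2\rightarrow
\Omega_{R|k}\otimes\kappa\rightarrow\Omega_{\kappa|k}\rightarrow0
\]
is exact. So the $du_j$ and $dy_j$ form a basis of $\Omega_{R|k}$. The
Jacobian criterion gives b) and the existence of $B$. The last assertion of
a) holds since $B$ is flat over $k[u]$ with regular fibers.
\end{proof}

\subsection{Valuation $p$-bases}
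Take a valuation $p$-basis $S$ of $(F,v)$. The values $vs_i$ are rationally
independent, since $vF$ is torsion free. The residues $y_jv$ are
algebraically independent over $k$, since $k$ is perfect. Hence $S$ is
algebraically independent over $k$, and $\delta(k(S))=0$.

\begin{lemma}\label{pbasis}
Take a transcendence basis $T$ of $F|k$ which contains $S$.

\noindent
a) \ The index $(vF:vk(T))$ is prime to $p$, and $Fv|k(T)v$ is separable.

\noindent
b) \ Every $z\in T\setminus S$ is valuation algebraic over
$k(T\setminus\{z\})$. If $\delta(F)>0$, then such an element $z$ exists.
\end{lemma}
\begin{proof}
For every subfield $E$ of $F$ containing $k(S)$, we have
\begin{equation}\label{vanish}
(vF/vE)\otimes k_0\>=\>0\qquad\mbox{and}\qquad\Omega_{Fv|Ev}\>=\>0\>.
\end{equation}
For $E=k(T)$ this gives a). Now take $E=k(T\setminus\{z\})$, and suppose that
$\delta(F|E)=0$. Then $vF/vE$ and $Fv|Ev$ are finitely generated, and hence
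finite by (\ref{vanish}). This implies $\delta(F|E)=\trdeg F|E=1$, a
contradiction. Hence $\delta(E(z)|E)=\delta(F|E)=1$. Finally, $T=S$ implies
$\delta(F)=0$.
\end{proof}

The next proposition is the known necessity of elimination of ramification,
with attention paid to the valuation $p$-basis.

\begin{proposition}\label{nec}
If the elements of a valuation $p$-basis $S$ are monomials in some chart $R$,
then $(F,v)$ admits elimination of the defect.
\end{proposition}
\begin{proof}
The elements $y_j\in S$ have value 0, so they are units of $R$. The
differentials of their residues are linearly independent in $\Omega_{Fv|k}$,
hence also in $\Omega_{\kappa|k}$, where $\kappa$ is the residue field of $R$.
We enlarge $y_1,\ldots,y_b$ to a family $y_1,\ldots,y_r$ as in
Lemma~\ref{spread}\,b), and put $T=\{u_1,\ldots,u_m,y_1,\ldots,y_r\}$.

Since the $s_i$ are monomials, the values $vu_j$ span $vF\otimes k_0$. So a
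subset of the $u_j$, together with $y_1,\ldots,y_b$, is a valuation $p$-basis
contained in $T$. The ring $R$ is a localization of an \'etale
$k[T]$-algebra, and the valuation ring of $k(T)^i$ is strictly henselian.
Therefore $R\subset k(T)^i$, which gives $d(F|k(T))=1$.
\end{proof}

\section{Ascent of monomialization}

\subsection{The case of tame extensions}
The argument in this subsection is the usual toric one, based on Abhyankar's
Lemma. For a normal local domain $R\subset\tilde F$ dominated by the
valuation ring of $\tilde F$, we denote by $R\sh$ its strict henselization,
taken inside that valuation ring. It is a normal domain, and it is faithfully
flat over $R$.

\begin{proposition}\label{tame}
Take a tame extension $F|F_0$ of real valued function fields. If $(F_0,v)$ is
monomializable, then so is $(F,v)$.
\end{proposition}
\begin{proof}
Take a finite set $Z\subset\cO_v\setminus\{0\}$, and enlarge it to a set
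$\{w_1,\ldots,w_r\}\subset\cO_v\setminus\{0\}$ whose values generate $vF$
modulo $vF_0$. Put $e=(vF:vF_0)$, and choose $a_i\in F_0$ with
$va_i=e\,vw_i$.

The field $F^i=F.F_0^i$ has degree $e$ over $F_0^i$. Since $e$ is prime to
$p$, there are units $\varepsilon_i$ of the valuation ring of $F^i$ with
$w_i^e=a_i\varepsilon_i^e$. The elements $\alpha_i=w_i/\varepsilon_i$ satisfy
$\alpha_i^e=a_i$. Comparing value groups, we find
$F^i=F_0^i(\alpha_1,\ldots,\alpha_r)$.

Every finite subset of the valuation ring of $F_0^i$ lies in $R\sh$ for a
suitable chart $R$ of $F_0$. So we can choose a chart $R$ of $F_0$, with
parameters $u_1,\ldots,u_m$ and with $K:=\Frac R\sh$, such that
\begin{itemize}
\item the $a_i$ are monomials in $R$,
\item $F.K=K(\alpha_1,\ldots,\alpha_r)$,
\item the elements $\varepsilon_i^{\pm1}$ are integral over $R\sh$.
\end{itemize}
Fix $e$-th roots of the $u_j$; this defines $u^\mu$ for
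$\mu\in\frac1e\Z^m$. Units of $R\sh$ have all their $e$-th roots in $R\sh$.
Hence $\alpha_i$ is a unit of $R\sh$ times $u^{\lambda_i}$, for some
$\lambda_i\in\frac1e\Z^m$. Let $M$ be the group generated by $\Z^m$ and the
$\lambda_i$. Then $F.K=K(u^\mu\mid\mu\in M)$. The $u_j$ are pairwise
non-associate primes of $R\sh$, so Kummer theory gives
$[F.K:K]=(M:\Z^m)$.

We apply Lemma~\ref{perron} to the image of $M$ under $\mu\mapsto vu^\mu$,
and add a basis of the kernel. This yields a basis $\mu_1,\ldots,\mu_m$ of
$M$ and an index $l$ with the following properties. The element
$x_j:=u^{\mu_j}$ has positive value for $j\leq l$ and value 0 for $j>l$. The
$\lambda_i$ and the standard basis vectors of $\Z^m$ have nonnegative
coordinates at $\mu_1,\ldots,\mu_l$. We put
\[
D\>=\>k[x_1,\ldots,x_l,x_{l+1}^{\pm1},\ldots,x_m^{\pm1}]\>\supseteq\>k[u]\>,
\qquad D'\>=\>R\sh\otimes_{k[u]}D\>.
\]
By Lemma~\ref{spread}\,a), $D'$ is flat over $D$ with regular fibers. In
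particular, it embeds in $K\otimes_{k(u)}k(x)$. This ring is the field $F.K$,
because $[k(x):k(u)]=(M:\Z^m)$. Let $R''$ be the localization of $D'$ at the
center of $v$. It is a regular local ring with quotient field $F.K$, and
$x_1,\ldots,x_l$ are part of a regular system of parameters. As $R''$ is
normal, the $\varepsilon_i$ are units of $R''$.

It remains to descend to $F$. Write $\mu_j$ as an integral combination of the
$\lambda_i$ and the standard basis vectors, and let $x'_j\in F$ be the
corresponding product of powers of the $w_i$ and of $u_1,\ldots,u_m$. Then
$x'_j/x_j$ is a unit of $R\sh$ times a product of powers of the
$\varepsilon_i$. Let $R'$ be the localization at the center of $v$ of the
integral closure in $F$ of
\[
R[x'_1,\ldots,x'_l,(x'_{l+1})^{\pm1},\ldots,(x'_m)^{\pm1}]\>.
\]
It is essentially of finite type over $k$, and $R'\subseteq R''$.

Conversely, the normal ring $(R')\sh$ contains $R\sh$, and its quotient field
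contains $F.K$. So it contains the $\varepsilon_i^{\pm1}$, hence $D'$, hence
$R''$. Thus $(R')\sh=(R'')\sh$. It follows that $R'$ is regular and that
$x'_1,\ldots,x'_l$ are part of a regular system of parameters of $R'$. Each
$w_i$ is a product of nonnegative powers of $x'_1,\ldots,x'_l$ and a unit of
$(R')\sh$. This unit lies in $F$, so it is a unit of $R'$.
\end{proof}

\subsection{The case of a valuation algebraic variable}
In this subsection, $(E(z),v)$ is a real valued function field in which $z$
is valuation algebraic over $E$. Then $vE\neq0$, so $vE$ is either dense in
$\R$ or discrete. An extension $v'$ of $v|_E$ to $E(z)$ is called
\textbf{residue transcendental} if $E(z)v'|Ev$ is transcendental. Such an
extension is real, and its transcendence defect is $\delta(E)$, one less than
that of $v$.

\begin{proposition}\label{dense}
Assume that $vE$ is dense in $\R$, and that all residue transcendental
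extensions of $v|_E$ to $E(z)$ are monomializable. Then $(E(z),v)$ is
monomializable.
\end{proposition}
\begin{proof}
Take a finite set $Z\subset\cO_v\setminus\{0\}$. Choose a finite set
$\mathcal P\subset E[z]\setminus\{0\}$ such that each element of $Z$ is a
quotient of two members of $\mathcal P$.

\smallskip\noindent
\underline{Step 1: the Gauss valuation.} \
Since $z$ is valuation algebraic, the extension $\tilde E(z)|\tilde E$ is
immediate. Hence $\{v(z-c)\mid c\in\tilde E\}$ has no maximal element. As
$vE$ is dense, we can choose $c\in\tilde E$ and $b\in E$ such that
\begin{equation}\label{choice}
v(z-a)\><\>vb\><\>v(z-c)\quad
\mbox{for all roots $a\in\tilde E$ of members of $\mathcal P$.}
\end{equation}
Let $v'$ be the Gauss valuation on $\tilde E(z)$ with respect to $(z-c)/b$.
It satisfies
\[
v'(z-a)\>=\>\min\{vb,\,v(c-a)\}\qquad\mbox{for all }a\in\tilde E\>.
\]
Its restriction to $E(z)$ is residue transcendental, and hence
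monomializable.

For $\alpha\in k$, let $\tau_\alpha$ be the automorphism of $\tilde E(z)$ over
$\tilde E$ given by $z\mapsto z+\alpha b$. It maps $E(z)$ onto itself. Put
$v_\alpha=v\circ\tau_\alpha$. For $a\in\tilde E$ we have
\[
v_\alpha(z-a)\>=\>v\big((z-c)+\alpha b+(c-a)\big)\>.
\]
This equals $v'(z-a)$ unless $(c-a)/b$ has residue $-\alpha$. Factoring into
linear polynomials, we obtain:
\begin{equation}\label{generic}
\mbox{for each $q\in E(z)$, \ $v_\alpha q=v'q$ \ for all but finitely many
$\alpha\in k$.}
\end{equation}
If $a$ is a root of a member of $\mathcal P$, then (\ref{choice}) shows that
$v(z-a)=v'(z-a)=v_\alpha(z-a)$ for every $\alpha$. Therefore,
\begin{equation}\label{same}
vf\>=\>v'f\>=\>v_\alpha f\qquad
\mbox{for all $f\in\mathcal P$ and all $\alpha\in k$.}
\end{equation}
In particular, $Z\subset\cO_{v'}$.

\smallskip\noindent
\underline{Step 2: a chart that controls all translates of $Z$.} \
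For $f\in\mathcal P$ and an indeterminate $X$, we write
\[
\frac{f(z+bX)}{f(z)}\>=\>\prod_a\Big(1+\frac{b}{z-a}\,X\Big)
\>=\>\sum_j h_{f,j}X^j\>,
\]
where $a$ runs through the roots of $f$ with multiplicities. The coefficients
$h_{f,j}$ lie in $E(z)$. Since $v'(z-a)<vb$, they satisfy $v'h_{f,j}\geq0$.

Choose a chart of $(E(z),v')$, with parameters $u_1,\ldots,u_m$, which
contains all $h_{f,j}$ and in which every $g\in Z$ is a monomial
$\varepsilon_g u^{\mu_g}$. Choose a subalgebra $B$ as in
Lemma~\ref{spread}\,a) which contains all $h_{f,j}$ and all
$\varepsilon_g^{\pm1}$. Note that $B$ has been chosen independently of
$\alpha$.

\smallskip\noindent
\underline{Step 3: translation.} \
The algebra $B$ is finitely generated and $k$ is infinite. So by
(\ref{generic}), there is some $\alpha\in k$ with $B\subset\cO_{v_\alpha}$.
Let $R$ be the localization of $B$ at the center of $v_\alpha$. By
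Lemma~\ref{spread}\,a), it is a chart of $(E(z),v_\alpha)$, with parameters
that include those $u_j$ which are not units of $R$. The elements of $Z$ are
monomials in this chart.

For $f\in\mathcal P$, the element
\[
\frac{\tau_{-\alpha}(f)}{f}\>=\>\sum_j h_{f,j}\,(-\alpha)^j
\]
lies in $B$. Its $v_\alpha$-value is $vf-v_\alpha f$, which is 0 by
(\ref{same}). Hence it is a unit of $R$. It follows that for $g\in Z$, the
element $\tau_{-\alpha}(g)$ is $g$ times a unit of $R$, and thus a monomial
in $R$.

Now $\tau_\alpha$ is an isomorphism of valued fields from $(E(z),v_\alpha)$
onto $(E(z),v)$. So $\tau_\alpha(R)$ is a chart of $(E(z),v)$, and every
$g=\tau_\alpha(\tau_{-\alpha}(g))$ in $Z$ is a monomial in it.
\end{proof}

If $vE$ is discrete, there may be no $b\in E$ satisfying (\ref{choice}). In
that case we can use two-dimensional regular rings instead.

\begin{proposition}\label{discrete}
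Assume that $vE$ is discrete and that $(E,v)$ is monomializable. Then
$(E(z),v)$ is monomializable.
\end{proposition}
\begin{proof}
Let $V$ be the valuation ring of $E$, and $\pi$ a uniformizer. Replacing $z$
by $z^{-1}$ if necessary, we assume $vz\geq0$. Let $R_0$ be the localization
of $V[z]$ at the center of $v$. Since $E(z)v|Ev$ is algebraic, $R_0$ is a
two-dimensional regular local ring, and $\pi$ is part of a regular system of
parameters. Let $R_0\subset R_1\subset\ldots$ be as in Lemma~\ref{quad}.

We claim that each $R_i$ has a regular system of parameters $x,y$ such that
$\pi$ is a unit times a product of powers of $x$ and $y$. Suppose this holds
for $R_i$, with $vx\leq vy$. Then $x$ is part of a regular system of
parameters of $R_{i+1}$. The element $y/x$ is either a unit of $R_{i+1}$, or
forms a regular system of parameters together with $x$. So the claim holds
for $R_{i+1}$.

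Take a finite set $Z\subset\cO_v\setminus\{0\}$. As $v$ is real, there is $N$
such that $\pi^N/g\in\cO_v$ for all $g\in Z$. For large $i$, the ring $R_i$
contains all $g$ and all $\pi^N/g$. Since $R_i$ is factorial, every $g\in Z$
is then a unit $\varepsilon_g$ of $R_i$ times a product of powers of $x$ and
$y$. We fix such an $i$.

We have to replace $R_i$ by a ring essentially of finite type over $k$. Write
$R_i$ as a quotient of $P=V[X]_{\mathfrak p}$, where $X$ is a finite tuple of
indeterminates. Both rings are regular. So $P$ has a regular system of
parameters $f_1,\ldots,f_r,\xi,\eta$, which we may take in $V[X]$, such that
the $f_j$ generate the kernel and $\xi,\eta$ map to $x,y$ up to units. We
change $x$, $y$ and the $\varepsilon_g$ by these units. Each $\varepsilon_g$
is the image of a quotient of two polynomials in $V[X]\setminus\mathfrak p$.

Choose a chart $A$ of $(E,v)$ which contains the coefficients of these
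polynomials and of $f_1,\ldots,f_r,\xi,\eta$. Let $Q$ be the localization of
$A[X]$ at $\mathfrak p\cap A[X]$. It is regular, and $Q\rightarrow P$ is a
local homomorphism. The elements $f_1,\ldots,f_r,\xi,\eta$ are linearly
independent in $\mathfrak m_P/\mathfrak m_P^2$, hence also in
$\mathfrak m_Q/\mathfrak m_Q^2$. Therefore $R:=Q/(f_1,\ldots,f_r)$ is regular,
and the images of $\xi$ and $\eta$ are part of a regular system of
parameters of $R$.

The rings $A$ and $V$ have the same quotient field $E$. Hence
$R_i\otimes_V E$ is a nonzero localization of the domain $R$. So the local
homomorphism $R\rightarrow R_i$ is injective, and $\Frac R=E(z)$. The
$\varepsilon_g$ are units of $R$. Thus $R$ is a chart in which all elements
of $Z$ are monomials.
\end{proof}

Propositions~\ref{tame}, \ref{dense} and \ref{discrete} together give:

\begin{corollary}\label{step}
Take a real valued function field $(F,v)$ which is a tame extension of
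$E(z)$, where $z$ is valuation algebraic over $E$. Assume that $(E,v)$ and all
residue transcendental extensions of $v|_E$ to $E(z)$ are monomializable.
Then $(F,v)$ is monomializable.
\end{corollary}

\section{Completion defect and defect quotient}
In this section we produce subfields $E(z)$ as in Corollary~\ref{step}. The
completion of the algebraic closure of a real valued field is algebraically
closed, and the separable closure is dense in it. If $E\subset F$, we regard
$\tilde E^c$ as the closure of $\tilde E$ in $\tilde F^c$.

\subsection{Function fields in a completed algebraic closure}
The following henselian rationality statement needs no hypothesis on the
defects of $E$. Its proof is the proof of the primitive element theorem,
with compactness in place of finiteness.

\begin{proposition}\label{prim}
Take a separable extension $F|E$ of transcendence degree 1 of real valued
function fields, and assume that $F\subset\tilde E^c$. Then there is
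$z\in F$, valuation algebraic over $E$, such that $F\subset E(z)^h$.
\end{proposition}
\begin{proof}
Put $C=\tilde E^c$. Write $F=E(x,y)$, where $x$ is a separating element. Then
$g(x,y)=0$ for some $g\in E[X,Y]$ with $g_Y(x,y)\neq0$. Let $G$ be the
compact group of all automorphisms of $E\sep|E$ which preserve $v$. It acts
on $C$ by isometries. For $a\in C$, the map $\sigma\mapsto\sigma a$ is
continuous, being a uniform limit of locally constant maps. Let $H$ be the
closed subgroup of $G$ which fixes $x$ and $y$.

Choose polynomials $A,B\in E[X,Y,X',Y']$ such that
\[
g(X',Y')-g(X,Y)\>=\>A\cdot(X'-X)+B\cdot(Y'-Y)\>.
\]
Let $A_\sigma$ and $B_\sigma$ be their values at $(x,y,\sigma x,\sigma y)$.
Then
\[
A_\sigma(\sigma x-x)+B_\sigma(\sigma y-y)\>=\>0\>,
\]
and for $\sigma\in H$ we have $A_\sigma=g_X(x,y)$ and
$B_\sigma=g_Y(x,y)\neq0$. We define $\varphi:G\rightarrow\mathbb P^1(C)$ by
\[
\varphi(\sigma)\>=\>\left\{\begin{array}{ll}
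(\sigma x-x:\sigma y-y)&\mbox{if }\sigma\notin H,\\
(B_\sigma:-A_\sigma)&\mbox{if }B_\sigma\neq0.
\end{array}\right.
\]
The two conditions define open sets which cover $G$, and the two formulas
agree on their intersection. So $\varphi$ is continuous and $\varphi(G)$ is
compact. The residue classes of $\mathbb P^1(C)$ are open, so $\varphi(G)$
meets only finitely many of them. Since $k$ is infinite and trivially valued,
there is $\lambda\in k$ with $(-\lambda:1)\notin\varphi(G)$. We put
$z=x+\lambda y$.

From $\varphi(1)\neq(-\lambda:1)$ we get $g_Y(x,y)-\lambda g_X(x,y)\neq0$.
This says that $dz\neq0$ in $\Omega_{F|E}$. Hence $z$ is transcendental over
$E$, and $F|E(z)$ is finite and separable. As $z\in C$, it is valuation
algebraic over $E$. By the choice of $\lambda$, every $\sigma\in G$ which
fixes $z$ lies in $H$.

Now take any automorphism $\rho$ of $E(z)\sep$ over $E(z)^h$. It preserves
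$v$, so its restriction to $E\sep$ is an element $\sigma\in G$. Since $E\sep$
is dense in $C$, the isometries $\rho$ and $\sigma$ agree on $E(z)\sep$. In
particular, $\sigma$ fixes $z$. Hence $\sigma\in H$, so $\rho$ fixes $F$. This
proves that $F\subset E(z)^h$.
\end{proof}

\begin{corollary}\label{notq}
If a real valued function field $(F,v)$ is not q-defectless, then it has a
subfield $E(z)$, with $z$ valuation algebraic over $E$, such that
$F\subset E(z)^h$.
\end{corollary}
\begin{proof}
By Lemma~\ref{kn}, $F^c|F$ is not separable, so $p>1$. Take a separating
transcendence basis $T$ of $F|k$; it is a $p$-basis of $F$. For $x\in T$, put
$E_x=k(T\setminus\{x\})$.

Suppose that for every $x\in T$ there is $\gamma\in\R$ with
$v(x-c)\leq\gamma$ for all $c\in\tilde E_x$. The logarithmic derivative with
respect to $x$ of a nonzero $q\in E_x(x)$ is an integral combination of
elements $1/(x-c)$. Hence $v(\partial q/\partial x)\geq vq-\gamma$. So every
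$\partial/\partial x$ extends by continuity to $k(T)^c$, and from there to
its finite separable extension $F^c$. It follows that $T$ is $p$-independent
in $F^c$. This means that $F^c|F$ is separable, a contradiction.

So for some $x\in T$, the values $v(x-c)$ with $c\in\tilde E_x$ are
unbounded. Then $v$ is nontrivial on $E_x$, and $x$ lies in the algebraically
closed field $\tilde E_x^c$. This field therefore contains $F$, and
Proposition~\ref{prim} applies with $E=E_x$.
\end{proof}

\subsection{The case of q-defectless function fields}
\begin{lemma}\label{qcase}
Take a real q-defectless valued function field $(F,v)$ and a transcendence
basis $T$ which contains a valuation $p$-basis. If $d_c(F|k(T))=1$, then
$F|k(T)$ is tame.
\end{lemma}
\begin{proof}
By Lemma~\ref{pbasis}\,a) and Lemma~\ref{kn}, it suffices to show that
$F|k(T)$ is separable. So we assume $p>1$, and put $L=k(T)^c$.

By Lemma~\ref{pbasis}\,a) and our hypothesis, $F^c|L$ is tame, and hence
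separable. The field $L^p(T)$ is finite over the complete field $L^p$, so it
is complete. As it contains $k(T)$, it equals $L$. Consequently,
$F^c=(F^c)^p(T)$.

On the other hand, $F^c|F$ is separable by Lemma~\ref{kn}. So a $p$-basis of
$F$, which has $|T|$ elements, remains $p$-independent in $F^c$. This forces
$T$ to be $p$-independent in $F^c$, and hence in $F$. Thus $T$ is a $p$-basis
of $F$, that is, a separating transcendence basis of $F|k$.
\end{proof}

\section{Proofs of the main theorems}
\noindent
{\bf Proof of Theorem~\ref{main}:}

\noindent
1.$\Rightarrow$2. is trivial, and 2.$\Rightarrow$3. is
Proposition~\ref{nec}.

\smallskip\noindent
3.$\Rightarrow$4. holds since the completion defect divides the defect.

\smallskip\noindent
4.$\Rightarrow$5.: Take a real $(F,v)$ with $\delta(F)>0$. If it is not
q-defectless, we apply Corollary~\ref{notq}, noting that a finite extension
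contained in the henselization is tame. If it is q-defectless, we take $T$ as
in assertion 4. By Lemma~\ref{qcase}, $F|k(T)$ is tame. By
Lemma~\ref{pbasis}\,b), some $z\in T$ is valuation algebraic over
$E=k(T\setminus\{z\})$.

\smallskip\noindent
5.$\Rightarrow$1.: By Theorem~\ref{rank}, it suffices to treat real valued
function fields. We use induction on $\delta(F)$. The case $\delta(F)=0$ is
Theorem~\ref{abh}. If $\delta(F)>0$, we take $E(z)$ as in assertion 5. Then
$(E,v)$ and all residue transcendental extensions of $v|_E$ to $E(z)$ are
real, of transcendence degree at most $n$, and of transcendence defect
$\delta(F)-1$. They are monomializable by the induction hypothesis. By
Corollary~\ref{step}, so is $(F,v)$. \qed

\medskip\noindent
{\bf Proof of Theorem~\ref{single}:}

\noindent
If $(F,v)$ is monomializable, then it admits elimination of the defect by
Proposition~\ref{nec}. It remains to show that $(F,v)$ is monomializable if
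it admits elimination of the defect or is not q-defectless. By
Theorem~\ref{abh}, we may assume $\delta(F)>0$. In both cases, $F$ is tame
over a subfield $E(z)$ with $z$ valuation algebraic over $E$. This follows
from Lemma~\ref{pbasis} in the first case and from Corollary~\ref{notq} in
the second. The valued function fields which appear in the hypothesis of
Corollary~\ref{step} have transcendence defect $\delta(F)-1$, so they are
monomializable by assumption. Hence $(F,v)$ is monomializable. \qed

\medskip\noindent
{\bf Proof of Theorem~\ref{uncond}:}

\noindent
We use induction on $m=\trdeg F|K$, for all pairs $(F,K)$ at once. If $m=0$,
then $(F,v)$ is Abhyankar and Theorem~\ref{abh} applies.

Assume $m>0$. Take a separating transcendence basis $x_1,\ldots,x_m$ of
$F|K$, and put $E=K(x_1,\ldots,x_{m-1})$. Then $F|E$ is separable, and
$F\subset\tilde K^c\subseteq\tilde E^c$. By Proposition~\ref{prim}, we have
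$F\subset E(z)^h$ for some $z\in F$ which is valuation algebraic over $E$. The
pair $(E,K)$ satisfies the hypotheses of the theorem, so $(E,v)$ is
monomializable by induction.

Now take a residue transcendental extension $v'$ of $v|_E$ to $E(z)$. We
extend it to the algebraic closure of $E(z)$ in such a way that it agrees
with $v$ on $\tilde E$. Since $E\subset\tilde K^c$, the field $E(z)$ lies in
the $v'$-completion of the algebraic closure of $K(z)$. In particular,
$E(z)v'$ is algebraic over $K(z)v'$. As $E(z)v'$ is transcendental over $Kv$,
so is $K(z)v'$. Hence $(K(z),v')$ is Abhyankar. The extension $E(z)|K(z)$ is
purely transcendental of degree $m-1$. So the induction hypothesis applies to
the pair $(E(z),K(z))$, and shows that $(E(z),v')$ is monomializable. By
Corollary~\ref{step}, $(F,v)$ is monomializable. \qed

\bigskip\bigskip\noindent
{\bf References}
\begin{list}{}{\setlength{\labelwidth}{4em}\setlength{\labelsep}{0em}%
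\setlength{\leftmargin}{4em}\setlength{\itemsep}{0pt}}
\newcommand{\lit}[1]{\item[{[#1]}\hfill]}

\lit{A} Abhyankar, S.: {\it On the valuations centered in a local domain},
Amer.\ J.\ Math.\ {\bf 78} (1956), 321--348.

\lit{CM} Cutkosky, S.\,D. -- Mourtada, H.: {\it Defect and local
uniformization}, Rev.\ R.\ Acad.\ Cienc.\ Exactas F\'{\i}s.\ Nat.\ Ser.\ A
Mat.\ {\bf 113} (2019), 4211--4226.

\lit{CP} Cossart, V. -- Piltant, O.: {\it Resolution of singularities of
threefolds in positive characteristic I, II}, J.\ Algebra {\bf 320} (2008),
1051--1082, and {\bf 321} (2009), 1836--1976.

\lit{EP} Engler, A. -- Prestel, A.: {\it Valued fields}, Springer (2005).

\lit{K1} Kuhlmann, F.-V.: {\it Value groups, residue fields and bad places of
rational function fields}, Trans.\ Amer.\ Math.\ Soc.\ {\bf 356} (2004),
4559--4600.

\lit{K2} Kuhlmann, F.-V.: {\it Elimination of ramification I: The Generalized
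Stability Theorem}, Trans.\ Amer.\ Math.\ Soc.\ {\bf 362} (2010), 5697--5727.

\lit{K3} Kuhlmann, F.-V.: {\it The Defect}, in: Commutative Algebra --
Noetherian and non-Noetherian perspectives, Springer (2011), 277--318.

\lit{K4} Kuhlmann, F.-V.: {\it Elimination of ramification II: Henselian
rationality}, Israel J.\ Math.\ {\bf 234} (2019), 927--958.

\lit{KK1} Knaf, H. -- Kuhlmann, F.-V.: {\it Abhyankar places admit local
uniformization in any characteristic}, Ann.\ Sci.\ \'Ec.\ Norm.\ Sup.\
{\bf 38} (2005), 833--846.

\lit{KK2} Knaf, H. -- Kuhlmann, F.-V.: {\it Every place admits local
uniformization in a finite extension of the function field}, Adv.\ Math.\
{\bf 221} (2009), 428--453.

\lit{KN} Kuhlmann, F.-V. -- Naseem, A.: {\it Defects of Algebraic Function
Fields, Completion Defects and Defect Quotients}, arXiv preprint (2013).

\lit{NS} Novacoski, J. -- Spivakovsky, M.: {\it Reduction of local
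uniformization to the rank one case}, in: Valuation Theory in Interaction,
European Math.\ Soc.\ (2014), 404--431.

\lit{S} San Saturnino, J.-C.: {\it Defect of an extension, key polynomials
and local uniformization}, J.\ Algebra {\bf 481} (2017), 91--119.

\lit{T} Temkin, M.: {\it Inseparable local uniformization}, J.\ Algebra
{\bf 373} (2013), 65--119.

\lit{Z} Zariski, O.: {\it Local uniformization on algebraic varieties},
Ann.\ of Math.\ {\bf 41} (1940), 852--896.
\end{list}

\end{document}
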